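\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\GL}{GL}

\title[Sharp counterexamples to Sard's theorem]{Sharp topologically nontrivial counterexamples to Sard's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary: 58C25; Secondary: 55Q40, 55S10, 57R40}
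\keywords{Sard theorem, rank of the derivative, suspension, Steenrod squares}

\begin{abstract}
Let $r<n$. We prove that there is a homotopically nontrivial map $f\in C^{1,\alpha}(\Sph^{n+1},\Sph^n)$ with $\rank df\le r$ everywhere if and only if $r\ge[\frac{n+3}{2}]$ and $\alpha<\frac1{2(n-r+1)}$. The case of $C^1$ maps settles two conjectures of Guth. We also show that if $m>n$ and $r\ge m/2$, then every class in $\pi_m(\Sph^n)$ contains a $C^1$ map of rank at most $r$, except when $r=m/2$ and the class is detected by a Steenrod square.
\end{abstract}

\maketitle

\section{Introduction}

Call a map \emph{essential} if it is not homotopic to a constant. An essential map $f:\Sph^{n+1}\to\Sph^n$ is onto. If it is of class $C^2$, Sard's theorem \cite{sard} therefore shows that
\begin{equation}\label{dense}
f(\{\rank df=n\})\ \text{ is dense in }\Sph^n.
\end{equation}
For $C^1$ maps, surjectivity says very little about the rank: Kaufman \cite{kaufman} mapped a cube onto a square by a $C^1$ map whose derivative has rank at most one at every point. Guth \cite[Section~13]{guth} asked whether a map between spheres can have deficient rank and still be essential. Wenger and Young \cite{WY} represented every double suspension in $\pi_m(\Sph^n)$, $m>n$, by a Lipschitz map of rank at most $n-1$ almost everywhere. Goldstein, Haj\l{}asz and Pankka \cite{GHP} obtained $C^1$ examples and proved the following.

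\begin{theorem}[Goldstein, Haj\l{}asz, Pankka]\label{GHP}
If $n=2,3$, then \eqref{dense} holds for all essential maps $f\in C^1(\Sph^{n+1},\Sph^n)$. If $n\ge4$, then some essential map $f\in C^1(\Sph^{n+1},\Sph^n)$ satisfies $\rank df\le n-1$ everywhere.
\end{theorem}

In the opposite direction, the main theorem of \cite{guth} implies that an essential $C^1$ map $\Sph^{n+1}\to\Sph^n$ has rank at least $[\frac{n+2}2]$ somewhere, where $[\,\cdot\,]$ is the integer part. The following two conjectures of Guth, recorded in \cite{GHP}, predict the exact threshold.

\medskip
\noindent{\sc Conjecture 1.} {\em For odd $n\ge5$, every essential $C^1$ map $\Sph^{n+1}\to\Sph^n$ has rank at least $[\frac{n+3}2]$ at some point.}

\medskip
\noindent{\sc Conjecture 2.} {\em For $n\ge4$, some essential $C^1$ map $\Sph^{n+1}\to\Sph^n$ has rank at most $[\frac{n+3}2]$ at all points.}
\medskip

Theorem~\ref{GHP} gives Conjecture~2 for $n=4,5$. The existence of an essential map of rank at most $n-2$ was left open in \cite{GHP}, and we know of no later progress. Our main result proves both conjectures. It also determines, for each admissible rank, how smooth the map can be. We use the convention $C^{1,0}=C^1$.

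\begin{theorem}\label{main}
Let $n\ge2$, $0\le r<n$ and $0\le\alpha\le1$. An essential map $f\in C^{1,\alpha}(\Sph^{n+1},\Sph^n)$ with $\rank df\le r$ everywhere exists if and only if
\begin{equation}\label{cond}
r\ge\left[\frac{n+3}{2}\right]\qquad\text{and}\qquad\alpha<\frac1{2(n-r+1)}.
\end{equation}
If \eqref{cond} fails, then $f(\{\rank df>r\})$ is dense in $\Sph^n$ for every essential map $f\in C^{1,\alpha}(\Sph^{n+1},\Sph^n)$.
\end{theorem}

The case $r=n-1$ gives a threshold that does not depend on the dimension.

\begin{corollary}
For $n\ge4$, property \eqref{dense} holds for all essential maps in $C^{1,\alpha}(\Sph^{n+1},\Sph^n)$ if and only if $\alpha\ge1/4$.
\end{corollary}

Our methods apply to all groups $\pi_m(\Sph^n)$ with $m>n$. For $f:\Sph^m\to\Sph^n$, let $C_f$ be the mapping cone, and let $\SH(f)\in\Z_2$ be nonzero exactly when
$$
\Sq^{m+1-n}:H^n(C_f;\Z_2)\to H^{m+1}(C_f;\Z_2)
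$$
is nonzero. This homotopy invariant is preserved by suspension, and it equals $1$ for the Hopf fibrations $\Sph^3\to\Sph^2$, $\Sph^7\to\Sph^4$, $\Sph^{15}\to\Sph^8$; see \cite[Section~4.L]{hatcher}. In particular, it detects the nonzero element of $\pi_{n+1}(\Sph^n)=\Z_2$, $n\ge3$.

\begin{theorem}\label{all}
Let $m>n\ge2$ and let $r\ge m/2$ be an integer. A class $a\in\pi_m(\Sph^n)$ contains a $C^1$ map with $\rank df\le r$ everywhere if and only if $r>m/2$ or $\SH(a)=0$.
\end{theorem}

Thus rank $[m/2]+1$ can be achieved in every class, and this is optimal for all suspensions of the three Hopf fibrations. Guth \cite{guth} proved that for $k>(m+1)/2$ every class contains maps of arbitrarily small $k$-dilation, that is, maps with $\sup|\Lambda^kdf|$ arbitrarily small. Wenger and Young \cite{WY} asked whether Guth's results have low rank counterparts. Theorem~\ref{all} decides, in this whole range of $k$, when the $k$-dilation can be zero.

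Theorems~\ref{main} and~\ref{all} rest on an obstruction and a construction. The obstruction, which contains Conjecture~1, is the following.

\begin{theorem}\label{lower}
If $m>n\ge2$ and $f:\Sph^m\to\Sph^n$ is Lipschitz with $\rank df\le m/2$ almost everywhere, then $\SH(f)=0$.
\end{theorem}

The idea of computing $\SH(f)$ from the action of $f\times f$ on a twisted product is due to Guth \cite[Section~5]{guth}. We add only a count of ranks, and we give a short self-contained proof.

The construction is the principal new ingredient. For real $s\ge1$ we write $C^s=C^{[s],s-[s]}$.

\begin{theorem}\label{upper}
Let $m>n$, $j\ge1$, and let $a\in\pi_m(\Sph^n)$ be a $2j$-fold suspension. Then for every $1\le s<m/n$ the class $a$ contains a $C^s$ map with $\rank df\le n-j$ everywhere.
\end{theorem}

For $j=1$ this is the result of \cite{WY,GHP} with better regularity. Those papers follow Kaufman: the complement of finitely many balls is mapped into the $(n-1)$-skeleton of a grid, and the procedure is repeated in each ball. To reach the $(n-j)$-skeleton, we replace the balls by a neighborhood of the dual $(j-1)$-skeleton. Such neighborhoods, moved by general position and then thickened, already appear in Guth's construction of maps of small dilation \cite[Sections~10--11]{guth}. There this is done once, whereas we have to do it at infinitely many scales with uniform estimates, and the neighborhood does not fall apart into separate pieces. We overcome this by working on a torus, where the next scale is a finite covering of the previous one.

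Below rank $m/2$ we do not know the complete answer for a general class. We do have the following bound.

\begin{proposition}\label{adams}
Suppose that $f\in C^1(\Sph^m,\Sph^n)$ has $\rank df\le r$ everywhere, and that $w\ge1$ is an integer with $w(r+1)\le n$. Then $f$ is homotopic to a composition of $w$ maps between finite complexes, each of which vanishes in reduced cohomology with field coefficients. Hence its stable class has Adams filtration at least $w$ at every prime.
\end{proposition}

A nonzero stable class has finite Adams filtration at some prime (see \cite{ravenel}), so its minimal rank grows linearly with $n$. For an odd prime $p$, an element of order $p$ in $\pi_{2p}(\Sph^3)$ has filtration one. By Theorem~\ref{upper} and Proposition~\ref{adams}, the minimal rank of its suspension in $\pi_{n+2p-3}(\Sph^n)$ lies between $[n/2]$ and $[n/2]+2$.

Section~\ref{prelim} collects the facts about suspensions and embeddings that we need. Section~\ref{steenrod} contains the proofs of Theorem~\ref{lower} and Proposition~\ref{adams}. In Section~\ref{deduce} we deduce Theorems~\ref{main} and~\ref{all} from Theorems~\ref{lower} and~\ref{upper}, and establish the bound on $\alpha$. Theorem~\ref{upper} is proved in Section~\ref{construction}.

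We write $D^p=[-1,1]^p$ and $\T^n=\R^n/\Z^n$, and we identify $\Sph^p$ with $\R^p\cup\{\infty\}$ when convenient, with $\infty$ as the base point. Smooth means $C^\infty$. Compact manifolds may have boundary and corners, and smooth maps on them are restrictions of smooth maps on slightly larger manifolds.

\section{Suspensions and framed embeddings}\label{prelim}

\begin{lemma}\label{susp}
If $a\in\pi_m(\Sph^n)$ contains a $C^s$ map of rank at most $r$, then its suspension contains a $C^s$ map of rank at most $r+1$.
\end{lemma}

\begin{proof}
Let $f$ be the given map, and let $\psi$ be a smooth map of $[-\frac\pi2,\frac\pi2]$ to itself that equals $\pm\frac\pi2$ near $\pm\frac\pi2$. Take $(x\cos t,\sin t)\mapsto(f(x)\cos\psi(t),\sin\psi(t))$, which is constant near each pole.
\end{proof}

\begin{lemma}\label{desusp}
Let $m>n>r\ge m/2$ and $a\in\pi_m(\Sph^n)$. If $r>m/2$ or $\SH(a)=0$, then $a$ is a $2(n-r)$-fold suspension.
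\end{lemma}

\begin{proof}
Put $k=m-n$. We have to desuspend $a$ to the sphere of dimension $2r-n\ge k$. By Freudenthal's theorem \cite[Corollary~4.24]{hatcher}, $a$ is an iterated suspension of a class $a'\in\pi_{2k+1}(\Sph^{k+1})$. This suffices when $r>m/2$.

If $\SH(a)=0$, the Hopf invariant of $a'$ is even. It is zero when $k$ is even. When $k$ is odd, we make it zero by adding a multiple of the Whitehead square of the identity, which has Hopf invariant $\pm2$ and trivial suspension. Finally, a class in $\pi_{2k+1}(\Sph^{k+1})$ with zero Hopf invariant is a suspension \cite[Chapter~XII]{whitehead}.
\end{proof}

A manifold is \emph{parallelized} if a trivialization of its tangent bundle has been chosen. The derivative of an immersion $\phi:A\to B$ between parallelized $p$-manifolds is then a map $d\phi:A\to\GL(p,\R)$. We call $\phi$ \emph{framed} if $d\phi$ is homotopic to the constant identity matrix. This depends only on the homotopy classes of the trivializations. Compositions and products of framed immersions are framed, and so are diffeomorphisms isotopic to the identity.

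A compact manifold $A$ is \emph{$q$-thin} if its interior contains a finite union $S$ of smoothly embedded closed simplices of dimension at most $q$ with the following property: for each neighborhood of $S$, the identity is isotopic, through embeddings $A\to A$, to an embedding into that neighborhood. Smooth regular neighborhoods of finite $q$-dimensional subcomplexes \cite{hirschreg} are $q$-thin. Thinness passes to finite coverings and to products with cubes.

The next lemma is a standard consequence of immersion theory and general position.

\begin{lemma}\label{framed}
Let $A$ and $B$ be parallelized $p$-manifolds, with $A$ compact and $q$-thin, and $\partial B=\varnothing$.
\begin{itemize}
\item[(a)] If $p\ge2q+1$, every continuous map $A\to B$ is homotopic to a framed embedding.
\item[(b)] If $p\ge2q+2$ and $\phi_0,\phi_1:A\to B$ are homotopic framed embeddings, then $\Theta\circ\phi_0=\phi_1$ for a diffeomorphism $\Theta$ of $B$ that is joined to the identity by a compactly supported isotopy.
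\end{itemize}
\end{lemma}

\begin{proof}
Since $q<p$, no component of $A$ is closed. The $h$-principle for immersions of open manifolds \cite[Chapter~7]{EM} then says that $\phi\mapsto(\phi,d\phi)$ is a weak homotopy equivalence from the space of immersions $A\to B$ to the space of continuous maps $A\to B\times\GL(p,\R)$.

In (a) we thus obtain a framed immersion $\phi$ in the given homotopy class. As $2q<p$, a generic small perturbation makes $\phi$ injective on $S$, and hence an embedding near $S$. We precompose it with an embedding of $A$ into this neighborhood that is isotopic to the identity.

In (b) we obtain a path of immersions $\phi_t$. As $2q+1<p$, a generic small perturbation with fixed ends makes every $\phi_t$ injective on $S$. By compactness, all $\phi_t$ are embeddings on one neighborhood of $S$. If $\rho$ is an embedding of $A$ into this neighborhood that is isotopic to the identity, then $\phi_0$, $\phi_0\circ\rho$, $\phi_1\circ\rho$ and $\phi_1$ are isotopic embeddings. The isotopy extension theorem \cite[Chapter~8]{hirsch} gives $\Theta$.
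\end{proof}

We also need a periodic version of the familiar folding of a long thin rectangle into a square.

\begin{lemma}\label{fold}
Let $n,k\ge1$. There is $C=C(n,k)$ such that for every integer $N\ge4$ there is a framed embedding
$$
J:\T^n\times D^k\to\T^n\times\inte D^k,\qquad J(x,t)=(x+J_1(x,t),J_2(x,t)),
$$
where $J_1$ is a smooth map into $\R^n$ with $|J_1|\le C/N$, and
$$
|dJ(v,w)|\ge C^{-1}\big(N^k|v|+N^{-n}|w|\big)\qquad\text{for }(v,w)\in\R^n\times\R^k.
$$
\end{lemma}

\begin{proof}
For $\ell\ge1$, join the vertical segments $\frac12\Z\times[-\ell,\ell]$, alternately at the top and at the bottom, by copies of one fixed arc. Choose the arc of height at most $1$, with nondecreasing first coordinate, and so that the result is a smooth embedded $1$-periodic curve. One period has length at least $4\ell$. The curve has a normal tubular neighborhood of a width $\rho\in(0,1)$ independent of $\ell$, in which arclength and normal distance are coordinates that distort lengths by a factor of at most $2$.

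For $0<b\le1\le a$ let $Z(a,b)=(\R/a\Z)\times[-b,b]$ be the flat cylinder. Put $p=a/\lceil aN/b\rceil$, so that $b/(2N)\le p\le b/N$, and put $\ell=b/(4p)\ge1$. Scale the curve and its neighborhood by $p$. We get a closed curve in $\inte Z(a,b)$ of length at least $ab/p\ge Na$, with a tubular neighborhood of width $\rho p\ge\rho b/(2N)$. Parametrizing the curve at constant speed and the normal segments linearly, we obtain an orientation preserving embedding
$$
\sigma:Z(Na,b/N)\to\inte Z(a,b),\qquad|d\sigma(v)|\ge\tfrac\rho4|v|.
$$
It is framed, because the tangent to the curve never points in the negative horizontal direction. If both circles are rescaled to length one, $\sigma$ moves the circle coordinate by at most $2/N$.

Starting from $\T^n\times D^k$, apply this once to each of the $nk$ pairs consisting of a circle factor and an interval factor, and compose the embeddings. The result is an embedding of $(\R/N^k\Z)^n\times[-N^{-n},N^{-n}]^k$ that multiplies the lengths of vectors by at least $(\rho/4)^{nk}$. Rescaling its domain gives $J$.
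\end{proof}

\section{Cohomological obstructions}\label{steenrod}

\begin{proof}[Proof of Theorem~\ref{lower}]
Put $i=2n-m-1$. If $i<0$, then $\Sq^{m+1-n}$ vanishes on all classes of degree $n$. So let $0\le i\le n-2$. For a pointed complex $Z$, let $\Gamma Z$ be the quotient of $\Sph^i\times(Z\wedge Z)$ by the involution $(\theta,z,z')\mapsto(-\theta,z',z)$, with the image of $\Sph^i\times\{*\}$ collapsed to a point. Let
$$
\Delta_Z:\RP^i_+\wedge Z\to\Gamma Z,\qquad\Delta_Z([\theta],z)=[\theta,z,z].
$$
By the construction of the Steenrod squares \cite[Section~4.L]{hatcher}, for every $u\in\tilde H^n(Z;\Z_2)$ the class $\sum_{l=0}^i\omega^l\times\Sq^{n-l}u$ lies in the image of $\Delta_Z^*$. Here $\omega^l$ generates $H^l(\RP^i;\Z_2)$. Since $n-i=m+1-n$, it suffices to show that $\Delta_{C_f}$ is homotopic to a constant.

We may assume that $f(\infty)=\infty$. Write $C_f=\Sph^n\cup_fB$, where the ball $B$ is the one-point compactification of $\R^m\times[0,\infty)$. Regard $\Sph^i$ as the unit sphere of $\R^{i+1}\subset\R^m$, and define
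$$
G:\RP^i_+\wedge B\to\Gamma\Sph^m\subset\Gamma B,\qquad G([\theta],(x,t))=[\theta,x+t\theta,x-t\theta].
$$
This map is continuous and agrees with $\Delta_B$ on $\RP^i_+\wedge\Sph^m$. As $\Gamma B$ is contractible, $G$ and $\Delta_B$ are homotopic relative to this subspace. Therefore $\Delta_{C_f}$ is homotopic to a map $\Delta'$ into $\Gamma\Sph^n$ whose values are the base point and points of the form
$$
[\theta,z,z]\qquad\text{or}\qquad[\theta,f(x+t\theta),f(x-t\theta)],\quad t>0.
$$

The space $\Gamma\Sph^n$ is the one-point compactification of the vector bundle $(\Sph^i\times\R^n\times\R^n)/\Z_2$ over $\RP^i$. The complement of any section contracts to the point at infinity along rays in the fibers. So it is enough to find a section that $\Delta'$ misses. For $y\in\R^n$ and a linear map $L:\R^{i+1}\to\R^n$, consider the section
$$
[\theta]\mapsto[\theta,y+L\theta,y-L\theta].
$$
The parameters $(y,L)$ form a space of dimension $2n+ni$. Almost every $L$ is injective, and then the section contains no point $[\theta,z,z]$. If it contains a point of the second kind, then, with $f_\pm=f(x\pm t\theta)\in\R^n$,
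\begin{equation}\label{bad}
(y,L)=\Big(\frac{f_++f_-}2,\ L'+\frac{f_+-f_-}2\otimes\theta\Big)
\end{equation}
for some linear map $L'$ with $L'\theta=0$. The pairs $(\theta,L')$ form a manifold of dimension $i+ni$. Hence the right side of \eqref{bad} is a locally Lipschitz function of $(\theta,L',x,t)$ on an open subset of a manifold of dimension $i+ni+m+1=2n+ni$.

By Fubini's theorem, for almost all $(\theta,x,t)$ the map $f$ is differentiable with rank at most $m/2$ at both points $x\pm t\theta$. Since \eqref{bad} depends smoothly on $(\theta,L',f_+,f_-)$, its rank is at most $i+ni+m<2n+ni$ almost everywhere. By the area formula its image has measure zero. Thus $\Delta'$ misses almost every section in our family.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{adams}]
Write $n=n_1+\dots+n_w$ with all $n_i>r$, and accordingly $f=(f_1,\dots,f_w)$ on $f^{-1}(\R^n)$. Let $\kappa_i:\R^{n_i}\to\Sph^{n_i}$ be a smooth map of degree one that equals $\infty$ outside $\frac12D^{n_i}$. In a fine smooth triangulation of $\Sph^m$, let $A\subset f^{-1}(\R^n)$ be the union of the closed simplices that meet $f^{-1}(D^n)$. Let $A_i$ be the union of the simplices of $A$ on which $\kappa_i\circ f_i\equiv\infty$. If the triangulation is fine enough, the frontier of $A$ lies in $\bigcup_iA_i$. Hence $f$ is homotopic to the composition
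$$
\Sph^m\longrightarrow(A/A_1)\wedge\dots\wedge(A/A_w)\xrightarrow{\ g_1\wedge\dots\wedge g_w\ }\Sph^n,
$$
where the first map is induced by the diagonal and $g_i$ by $\kappa_i\circ f_i$.

Since $\kappa_i\circ f_i$ has rank less than $n_i$, the image of the $n_i$-skeleton of $A$ has measure zero. So $g_i$ is homotopic to a constant on the $n_i$-skeleton, and it vanishes in reduced cohomology. Applying the maps $g_i$ one at a time and using the K\"unneth formula, we get the required factorization.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{all}}\label{deduce}

In this section we assume Theorem~\ref{upper}.

\begin{proof}[Proof of Theorem~\ref{all}]
The condition is necessary by Theorem~\ref{lower}. Conversely, if $r\ge n$, any smooth representative will do. If $r<n$, apply Lemma~\ref{desusp} and Theorem~\ref{upper} with $j=n-r$.
\end{proof}

The bound on $\alpha$ uses the following sharp form of Sard's theorem, due to Moreira \cite{moreira}. We denote Hausdorff measure by $\HH^t$.

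\begin{lemma}\label{moreira}
Let $f$ be a $C^{1,\alpha}$ map from an open subset of $\R^m$ to $\R^n$, and let $p<n\le m$. Then $\HH^{p+\frac{m-p}{1+\alpha}}\big(f(\{\rank df\le p\})\big)=0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that \eqref{cond} holds. Put $j=n-r$ and $n_0=2j+2$, so that $n_0\le n$ and $1+\alpha<(n_0+1)/n_0$. By Theorem~\ref{upper}, the $2j$-fold suspension of the Hopf fibration $\Sph^3\to\Sph^2$ is homotopic to a $C^{1,\alpha}$ map $\Sph^{n_0+1}\to\Sph^{n_0}$ of rank at most $n_0-j$. Applying Lemma~\ref{susp} $n-n_0$ times, we get an essential $C^{1,\alpha}$ map $\Sph^{n+1}\to\Sph^n$ of rank at most $n-j=r$.

Now suppose that \eqref{cond} fails and that $f\in C^{1,\alpha}(\Sph^{n+1},\Sph^n)$ has rank at most $r$ everywhere. We show that $f$ is not essential. For $n=2$ this is contained in Theorem~\ref{GHP}. For $n\ge3$ and $r\le(n+1)/2$ it follows from Theorem~\ref{lower}. So we may assume that $2r\ge n+2$ and $\alpha=\frac1{2(n-r+1)}$. The idea is to write the class of $f$ as a sum of suspensions of maps to which Theorem~\ref{lower} applies.

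Put $l=2r-n-1\ge1$. For $p=l-1$ we have $n-p=1/\alpha$, and therefore $p+\frac{n+1-p}{1+\alpha}=n$. By Lemma~\ref{moreira}, for almost every $y\in\Sph^n$ we have $\rank df\ge l$ on $f^{-1}(y)$. Since $\rank df<n$ everywhere, the coarea formula also gives $\HH^1(f^{-1}(y))=0$ for almost every $y$. Choose $y$ with both properties. After a rotation, $y=0\in\R^n\subset\Sph^n$. The set $E=f^{-1}(0)$ is compact and totally disconnected.

Near each point of $E$, some $l$ components of $f$ can be completed to a $C^1$ coordinate system $(t,z)$, ranging over an open cube in $\R^l\times\R^{n+1-l}$. After a permutation of the coordinates in the target,
$$
f(t,z)=(t,g_t(z)),\qquad\rank dg_t\le r-l,
$$
and in this chart $E\subset\{t=0\}$. Split $E$ into finitely many disjoint compact sets $E_i$, each contained in one such chart. Choose open neighborhoods $O_i$ of $E_i$ with disjoint closures, where $O_i$ is relatively compact in its chart and has the form $(-\delta,\delta)^l\times O_i'$. For small $\eps<\delta$ we have $f^{-1}(\eps D^n)\subset\bigcup_iO_i$.

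Let $\kappa:\Sph^n\to\eps D^n/\partial(\eps D^n)\cong\Sph^n$ be the collapsing map. Let $f_i$ be equal to $\kappa\circ f$ on $O_i$ and to the base point elsewhere. Since $n\ge3$, the group $\pi_{n+1}(\bigvee_i\Sph^n)$ is the direct sum of the groups of the summands, and so $[f]=\pm\sum_i[f_i]$.

Fix $i$. We have $g_t(z)\notin\eps D^{n-l}$ whenever $t\in\eps D^l$ and $z\in\partial O_i'$. Hence the maps $\kappa(t,g_{\tau t}(z))$, $0\le\tau\le1$, extended by the base point outside $O_i$, form a homotopy. It shows that, up to sign, $[f_i]$ is the $l$-fold suspension of the class of
$$
h:\Sph^{n+1-l}\to\Sph^{n-l},\qquad h=\kappa'\circ g_0\ \text{ on }O_i',\qquad h=\infty\ \text{ elsewhere}.
$$
Here $\kappa'$ is a smooth map of degree one that equals $\infty$ outside $\eps D^{n-l}$. The map $h$ is of class $C^1$ and
$$
\rank dh\le r-l=\frac{n+1-l}2.
$$
By Theorem~\ref{lower}, $\SH(h)=0$. As $n-l=2(n-r)+1\ge3$, it follows that $[h]=0$. Thus all $[f_i]$ vanish and $f$ is not essential.

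For the last assertion we use a stretching argument, as in \cite{GHP}. Suppose that $f(\{\rank df>r\})$ misses an open ball. Let $\kappa:\Sph^n\to\Sph^n$ be a smooth map of degree one that is constant outside a compact subset of this ball. Then $\kappa\circ f$ is a $C^{1,\alpha}$ map of rank at most $r$, homotopic to $f$. By what we have proved, $f$ is not essential.
\end{proof}

\section{Proof of Theorem~\ref{upper}}\label{construction}

We may assume that $n-2j\ge2$, since otherwise $a=0$. Put
$$
k=m-n,\qquad d=2j-1,\qquad c=n-d.
$$
For a continuous map $h:\partial D^{c+k}\to\partial D^c$, define $H:\R^{c+k}\to\R^c$ by $H(tz)=th(z)$ for $t\ge0$ and $z\in\partial D^{c+k}$. Since $a$ is a $2j$-fold suspension, we can choose $h$ so that
$$
\id_{\R^d}\times H:\R^m\to\R^n,
$$
extended to the one-point compactifications, represents $a$. Note that $H$ is positively homogeneous and $|H(z)|_\infty=|z|_\infty$.

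Let $\T=\T^n$. Consider the $(n-j)$-skeleton of $\T$ and the dual $(j-1)$-skeleton,
\begin{align*}
X&=\{x\in\T:\text{at least $j$ coordinates of $x$ equal }0\},\\
Q&=\{x\in\T:\text{at least $n-j+1$ coordinates of $x$ equal }\tfrac12\}.
\end{align*}
They are disjoint, and $Q$ is connected. We first find a neighborhood of $Q$ that splits off the factor $D^c$.

\begin{lemma}\label{product}
There are a compact, connected, $(j-1)$-thin $d$-manifold $Y\subset\R^d$ and a framed embedding $Y\times D^c\to\T\setminus X$ whose image $W$ contains $Q$ in its interior.
\end{lemma}

\begin{proof}
Since $d=2\dim Q+1$, there is a piecewise linear copy of $Q$ in $\R^d$. Let $Y$ be a smooth regular neighborhood of it, and let $W_0$ be a smooth regular neighborhood of $Q$ in $\T\setminus X$. Both are homotopy equivalent to $Q$, so there are maps
$$
u:W_0\to\inte(Y\times D^c),\qquad v:Y\times D^c\to\T\setminus X
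$$
such that $v\circ u$ is homotopic in $\T\setminus X$ to the inclusion. By Lemma~\ref{framed}(a) we may take $u$ and $v$ to be framed embeddings. As $n\ge2j$, Lemma~\ref{framed}(b) gives a diffeomorphism $\Theta$ of $\T\setminus X$, isotopic to the identity, for which $\Theta\circ v\circ u$ is the inclusion. The required embedding is $\Theta\circ v$.
\end{proof}

From now on we identify $W$ with $Y\times D^c$. Its product parallelization is homotopic to the one that it inherits from $\T$.

Let $O$ be the set of points of $\T$ that have at least $n-j+1$ coordinates at distance less than $\delta$ from $\frac12$. Fix $\delta\in(0,\frac12)$ so small that $\overline O\subset\inte W$. Choose a smooth nondecreasing $\lambda:\R\to\R$ with $\lambda(t+1)=\lambda(t)+1$ and $\lambda=0$ on $[-\frac12+\delta,\frac12-\delta]$. For $0\le\tau\le1$, let $\Lambda_\tau:\T\to\T$ act on each coordinate by $t\mapsto(1-\tau)\lambda(t)+\tau t$, and put $\Lambda=\Lambda_0$. Then:
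\begin{itemize}
\item $\Lambda_1=\id$, and $\Lambda_\tau$ is a diffeomorphism for $\tau>0$;
\item the Lipschitz constants of the maps $\Lambda_\tau$ are bounded independently of $\tau$;
\item $\Lambda_\tau(X)\subset X$ and $\Lambda(\T\setminus O)\subset X$.
\end{itemize}
In particular, $\Lambda$ maps a neighborhood of $X$ into $X$.

The manifold
$$
U=W\times D^k=Y\times D^{c+k}
$$
will play the role of the ball in \cite{WY,GHP}. Until the end of the construction we view it as a subset of $\T\times\R^k$, with the flat metric. Both $U$ and $\partial U$ are connected. Define
$$
\eta:U\to W,\qquad\eta(y,z)=(y,H(z)).
$$
It maps $\partial U$ into $\partial W$. Choose a continuous $\zeta:U\to\R^n$ so that $\eta+\zeta:U\to\T$ is smooth, and so small that $\eta+t\zeta$ maps $\partial U$ into $\T\setminus\overline O$ for $0\le t\le1$. Then
$$
\beta=\Lambda\circ(\eta+\zeta):U\to\T
$$
is smooth, maps a neighborhood of $\partial U$ into $X$, and is homotopic to $\Lambda\circ\eta$ as a map of pairs $(U,\partial U)\to(\T,X)$.

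Next we pass to a finer scale. For an integer $K\ge2$, let $\mu:\T\to\T$ be multiplication by $K$, and put
$$
X_K=\mu^{-1}(X)\supset X,\qquad W_K=\mu^{-1}(W),\qquad U_K=W_K\times D^k.
$$
Let $\pi=\mu\times\id:U_K\to U$. The maps $\Lambda^K_\tau(x)=\Lambda_\tau(Kx)/K$, computed in $\R^n$, descend to $\T$ and preserve $X_K$. The map $\Lambda^K=\Lambda^K_0$ sends both $\T\setminus W_K$ and a neighborhood of $X_K$ into $X_K$.

The covering $\mu:W_K\to W$ is the product of a finite covering $Y_K\to Y$ with the identity of $D^c$. Thus $W_K=Y_K\times D^c$ and $U_K=Y_K\times D^{c+k}$, and all three manifolds are $(j-1)$-thin. We give $Y_K$ the lifted parallelization. The product parallelization of $W_K$ is then homotopic to the one inherited from $\T$. Define
$$
\eta_K:U_K\to W_K,\quad\eta_K(y,z)=(y,H(z)),\qquad\beta_K=\Lambda^K\circ\big(\eta_K+K^{-1}\zeta\circ\pi\big).
$$
Then
\begin{equation}\label{lift}
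\mu\circ\beta_K=\beta\circ\pi.
\end{equation}
Hence $\beta_K$ is smooth and maps a neighborhood of $\partial U_K$ into $X_K$. It is homotopic to $\Lambda^K\circ\eta_K$ as a map of pairs $(U_K,\partial U_K)\to(\T,X_K)$.

Theorem~\ref{upper} will follow by iterating the next lemma.

\begin{lemma}\label{step}
There is a constant $C_0$ with the following property. For every sufficiently large integer $N$ and $K=N^m$, there are an embedding $I:U_K\to\inte U$ with image $V$ and a smooth map $F:U\to\T$ such that
\begin{itemize}
\item[(i)] $g=\pi\circ I^{-1}:V\to U$ satisfies $|dg|\le C_0N^n$;
\item[(ii)] $F\circ I=\beta_K$ and $F(U\setminus V)\subset X_K$;
\item[(iii)] $F=\beta+\varphi_0$, where $\varphi_0:U\to\R^n$ is smooth and vanishes near $\partial U$.
\end{itemize}
\end{lemma}

We first finish the proof of the theorem. Since $s<m/n$, we can fix $N$ so large that $M=C_0N^n$ satisfies $M\ge2$ and $M^s<K$.

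For a map $\varphi:U\to\R^n$ that vanishes near $\partial U$, let $P\varphi$ be equal to $K^{-1}\varphi\circ g$ on $V$ and to zero elsewhere. Since $g(\partial V)=\partial U$, the operator $P$ preserves smoothness. Put $\varphi_i=P^i\varphi_0$, and extend these maps by zero to $\T\times\R^k$. The chain rule gives
$$
\|d^p\varphi_{i+1}\|_\infty\le\frac1K\Big(M^p\|d^p\varphi_i\|_\infty+C_p\sum_{1\le l<p}\|d^l\varphi_i\|_\infty\Big),
$$
with $C_p$ independent of $i$. By induction on $p$ we get $\|d^p\varphi_i\|_\infty\le C_p'(M^p/K)^i$ for all $p\ge0$. Interpolation between consecutive values of $p$ yields
$$
\|\varphi_i\|_{C^s}\le C(M^s/K)^i.
$$
Thus $\varphi=\sum_{i\ge0}\varphi_i$ is of class $C^s$. It vanishes near $\partial U$, because all terms with $i\ge1$ are supported in $V$. Define
$$
f=\beta+\varphi=F+P\varphi:U\to\T.
$$
By (ii) and \eqref{lift},
\begin{equation}\label{selfsim}
f(U\setminus V)\subset X_K\qquad\text{and}\qquad\mu\circ f=f\circ g\ \text{ on }V.
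\end{equation}

We claim that $\rank df\le n-j$ everywhere. This holds on the relatively open set $U\setminus V$, because $X_K$ has dimension $n-j$. For $x\in V$, \eqref{selfsim} gives
$$
K\,df(x)=df(g(x))\circ dg(x).
$$
So the bound holds at every point whose orbit under $g$ eventually leaves $V$. If the orbit of $x$ stays in $V$, then $|df(x)|\le(M/K)^i\|df\|_\infty$ for all $i$, and $df(x)=0$. This proves the claim.

Let $\kappa:\T\to\Sph^n$ be a smooth map of degree one with $\kappa(X)=\{\infty\}$. Now regard $U=Y\times D^{c+k}$ as a subset of $\R^m\subset\Sph^m$. Since $\kappa\circ f=\infty$ near $\partial U$, extending it by $\infty$ gives a $C^s$ map $\tilde f:\Sph^m\to\Sph^n$ of rank at most $n-j$.

Deforming $\varphi$ and then $\zeta$ linearly to zero, we see that $\tilde f$ is homotopic to the map that equals $\kappa\circ\Lambda\circ\eta$ on $U$ and $\infty$ elsewhere. This map is $G\circ(\id\times H)$, where $G:\Sph^n\to\Sph^n$ equals $\kappa\circ\Lambda$ on $Y\times D^c=W$ and $\infty$ elsewhere. The map $\kappa\circ\Lambda:\T\to\Sph^n$ has degree one and equals $\infty$ outside $O\subset\inte W$, and the identification of $Y\times D^c$ with $W$ preserves orientation. Hence $\deg G=1$ and $[\tilde f]=a$. Theorem~\ref{upper} is proved, up to Lemma~\ref{step}.

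\begin{proof}[Proof of Lemma~\ref{step}]
We first obtain a continuous version of (ii) for an embedding $E$ over which we have no metric control. Then we move $E$ to an embedding that satisfies (i). Finally we smooth the resulting map.

\medskip
\noindent{\em Step 1.} The compact set $W_K$ is disjoint from $X_K$, and $\Lambda(\T\setminus O)\subset X\subset X_K$. Hence there is $\tau_0>0$, depending on $K$, such that
\begin{equation}\label{squeeze}
\Lambda_\tau(\T\setminus O)\cap W_K=\varnothing\qquad\text{for }0\le\tau\le\tau_0.
\end{equation}
Therefore
$$
\iota=\Lambda_{\tau_0}^{-1}|_{W_K}:W_K\to O\subset\inte W
$$
is a framed embedding, and $|d\iota(v)|\ge C^{-1}|v|$ with $C$ independent of $K$.

Since $\dim Y_K=2(j-1)+1$, Lemma~\ref{framed}(a) gives a framed embedding $e:Y_K\to\inte Y$ homotopic to the $Y$-component of $y\mapsto\iota(y,0)$. This is where we need all $2j$ suspensions. Define framed embeddings $\iota_0:W_K\to\inte W$ and $E:U_K\to\inte U$ by the same formula
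$$
(y,z)\mapsto(e(y),z/2),
$$
with $z\in D^c$ and $z\in D^{c+k}$ respectively. As $H$ is homogeneous and preserves the maximum norm,
\begin{equation}\label{commute}
\eta\circ E=\iota_0\circ\eta_K\qquad\text{and}\qquad\eta^{-1}(\iota_0(W_K))=E(U_K).
\end{equation}
The embeddings $\iota_0$ and $\iota$ are homotopic in $\inte W$. By Lemma~\ref{framed}(b), $\Theta\circ\iota_0=\iota$ for a diffeomorphism $\Theta$ of $W$ that is isotopic to the identity relative to $\partial W$. Put
$$
\gamma=\Lambda^K\circ\Lambda_{\tau_0}\circ\Theta\circ\eta:U\to\T.
$$
Since $\Lambda_{\tau_0}\circ\Theta$ is injective and $\Lambda_{\tau_0}\circ\Theta\circ\iota_0$ is the inclusion of $W_K$, it follows from \eqref{commute} that
\begin{equation}\label{gamma}
\gamma\circ E=\Lambda^K\circ\eta_K\qquad\text{and}\qquad\gamma(U\setminus E(U_K))\subset X_K.
\end{equation}

Moreover, $\gamma$ is homotopic to $\beta$ as a map of pairs $(U,\partial U)\to(\T,X_K)$. Indeed, first deform $\Theta$ to the identity. Next use $\Lambda^K\circ\Lambda_\tau\circ\eta$ with $\tau$ going from $\tau_0$ to $0$; these maps send $\partial U$ into $X_K$ by \eqref{squeeze}. Then use $\Lambda^K_\tau\circ\Lambda\circ\eta$ with $\tau$ going from $0$ to $1$; these maps send $\partial U$ into $X_K$ because $\Lambda(\eta(\partial U))\subset X\subset X_K$. We arrive at $\Lambda\circ\eta$, which is homotopic to $\beta$ as a map of pairs.

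\medskip
\noindent{\em Step 2.} Let $J$ be the embedding from Lemma~\ref{fold}, and put
$$
I=J\circ(\iota\times\id):U_K\to\T\times\inte D^k.
$$
The set $\overline O\subset\inte W$ does not depend on $N$, and $|J_1|\le C/N$. So for large $N$ the image $V$ of $I$ lies in $\inte U$, and shrinking $J_1$ and $J_2$ linearly to zero is a homotopy in $\inte U$ from $I$ to $(x,t)\mapsto(\iota(x),0)$. Hence $I$ and $E$ are homotopic framed embeddings of $U_K$ into $\inte U$. By Lemma~\ref{framed}(b), $\Phi\circ I=E$ for a diffeomorphism $\Phi$ of $U$ that is isotopic to the identity relative to $\partial U$. Consequently $\gamma\circ\Phi$ satisfies \eqref{gamma} with $I$ in place of $E$, and it is still homotopic to $\beta$ as a map of pairs.

Since $d\pi(v,w)=(Kv,w)$ and $K=N^{n+k}$, we have
$$
|dI(v,w)|\ge C_0^{-1}\big(N^k|v|+N^{-n}|w|\big)\ge C_0^{-1}N^{-n}|d\pi(v,w)|,
$$
with $C_0$ independent of $N$. This proves (i).

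\medskip
\noindent{\em Step 3.} On $V$, deform $\gamma\circ\Phi=\Lambda^K\circ\eta_K\circ I^{-1}$ to $\beta_K\circ I^{-1}$, keeping $\partial V$ in $X_K$. On $\partial U$, deform $\gamma\circ\Phi$ to $\beta$ within $X_K$. Extend these homotopies over $U\setminus\inte V$ as a homotopy of maps into $X_K$. We obtain a continuous map $F_0:U\to\T$, homotopic to $\beta$, with
$$
F_0=\beta\ \text{ on }\partial U,\qquad F_0\circ I=\beta_K,\qquad F_0(U\setminus V)\subset X_K.
$$
The maps $\beta$ and $\beta_K\circ I^{-1}$ are smooth and take values in $X_K$ in neighborhoods of $\partial U$ and $\partial V$ respectively; for the second map we use the extension slightly beyond $V$. After a further homotopy in collars of $\partial U$ and $\partial V$, we may therefore assume that $F_0$ agrees with these maps near $\partial U$ and near $V$. In particular, $F_0$ is smooth on an open neighborhood $\Omega$ of $V\cup\partial U$.

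Let $\chi:U\to[0,1]$ be smooth, supported in $\Omega$, and equal to $1$ near $V\cup\partial U$. Let $F_1$ be a smooth map, uniformly close to $F_0$, that agrees with $F_0$ on the support of $\chi$. Define
$$
F(x)=\Lambda^K_{\chi(x)}(F_1(x)).
$$
Then $F$ is smooth, homotopic to $\beta$, and equal to $F_0$ near $V\cup\partial U$. Let $x\notin V$. If $\chi(x)>0$, then $F_1(x)\in X_K$, and so $F(x)\in X_K$. If $\chi(x)=0$, then $F_1(x)$ is close to $X_K$, and again $F(x)=\Lambda^K(F_1(x))\in X_K$. This proves (ii).

Finally, $F-\beta:U\to\T$ is homotopic to a constant, so it lifts to a smooth map $\varphi_0:U\to\R^n$. The lift takes values in $\Z^n$ near $\partial U$. Since $\partial U$ is connected, we can choose it to vanish there. This proves (iii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{EM} Y. Eliashberg, N. Mishachev, {\em Introduction to the $h$-principle}. Graduate Studies in Mathematics 48, Amer. Math. Soc., 2002.

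\bibitem{GHP} P. Goldstein, P. Haj\l{}asz, P. Pankka, Topologically nontrivial counterexamples to Sard's theorem. {\em Int. Math. Res. Not. IMRN}; arXiv:1804.07658.

\bibitem{guth} L. Guth, Contraction of areas vs. topology of mappings. {\em Geom. Funct. Anal.} 23 (2013), 1804--1902.

\bibitem{hatcher} A. Hatcher, {\em Algebraic topology}. Cambridge University Press, 2002.

\bibitem{hirschreg} M. W. Hirsch, Smooth regular neighborhoods. {\em Ann. of Math.} 76 (1962), 524--530.

\bibitem{hirsch} M. W. Hirsch, {\em Differential topology}. Graduate Texts in Mathematics 33, Springer, 1976.

\bibitem{kaufman} R. Kaufman, A singular map of a cube onto a square. {\em J. Differential Geom.} 14 (1979), 593--594.

\bibitem{moreira} C. G. T. de A. Moreira, Hausdorff measures and the Morse--Sard theorem. {\em Publ. Mat.} 45 (2001), 149--162.

\bibitem{ravenel} D. C. Ravenel, {\em Complex cobordism and stable homotopy groups of spheres}. Academic Press, 1986.

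\bibitem{sard} A. Sard, The measure of the critical values of differentiable maps. {\em Bull. Amer. Math. Soc.} 48 (1942), 883--890.

\bibitem{WY} S. Wenger, R. Young, Lipschitz homotopy groups of the Heisenberg groups. {\em Geom. Funct. Anal.} 24 (2014), 387--402.

\bibitem{whitehead} G. W. Whitehead, {\em Elements of homotopy theory}. Graduate Texts in Mathematics 61, Springer, 1978.

\end{thebibliography}

\end{document}
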